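# Earth mover distance on grids beyond $L_1$: negative type, sketching and streaming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gartland, Ostrovskii, Rabani and Young proved that earth mover distance (EMD) over the grid $[m]^d$, $d\ge2$, has $L_1$-distortion $\Omega(d\log m)$. We prove the same optimal bound for embeddings into squared Hilbert space, and so into every metric of negative type. More generally, every $s$-bit communication protocol that approximates this distance within a factor $D$ satisfies $sD=\Omega(d\log m)$. For these two problems no explicit growth rate in $m$ was known, even in the plane. For one-way protocols we also prove $sD\ge c\,2^{cd/D}$, which improves exponentially on the previous bound $sD=\Omega(d)$. Hence every constant-factor, one-pass streaming algorithm for high-dimensional EMD needs polynomial space.

## 1. Introduction

For a finite metric space $X$, let $\mathrm{TC}(X)$ be the space of signed measures of total mass zero, with the transportation cost norm
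$$\|\mu\|=\sup\Big\{\int f\,d\mu:\ f \text{ is 1-Lipschitz}\Big\}.$$
The induced metric space of probability measures is $\mathrm{EMD}(X)$. Let $\mathrm{EMD}_n(X)$ be the space of $n$-point multisets, with the minimum matching cost $\|A-B\|$ as distance. Up to scaling, it is a subset of $\mathrm{EMD}(X)$.

The grid $[m]^d$ carries the $\ell_1$ metric. We assume $m,d,n\ge2$ and write $N=m^d$. The letters $c,C$ denote positive universal constants.

In the problem $\mathrm{Gap}(r,D)$, Alice holds a multiset $A$ and Bob holds a multiset $B$. They must distinguish $\|A-B\|\le r$ from $\|A-B\|>Dr$ with error probability at most $1/3$. They share random coins and may communicate $s\ge1$ bits. In a *one-way* protocol, Alice sends one $s$-bit message and Bob answers. Sketches and one-pass streaming algorithms give one-way protocols.

### Previous results

**Theorem A** (Gartland, Ostrovskii, Rabani and Young [GORY]). *Every embedding of $\mathrm{TC}([m]^d)$ or $\mathrm{EMD}([m]^d)$ into $L_1$ has distortion at least $c\log N$.*

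The case $m=2$ is due to Khot and Naor [KN], and the case $d=2$ to Gartland and Ostrovskii [GO]. The matching upper bound follows from [Ch, FRT].

An $L_1$ metric is a squared Hilbertian distance, and it has constant-size, constant-factor sketches. Neither property implies embeddability into $L_1$ with bounded distortion (see [KV, AKR]). Much less was known about obstructions to these two weaker properties.

- Naor and Schechtman [NS] proved that the distortion of $\mathrm{EMD}([m]^2)$ into squared Hilbert space tends to infinity. Their compactness proof gives no rate.
- Andoni, Krauthgamer and Razenshteyn [AKR] proved that planar EMD has no sketch with both $s$ and $D$ bounded, again without a rate. They also showed that a sketch for a norm gives an $\ell_1$ embedding of distortion $O(sD\log\dim)$. Combined with Theorem A, this gives only $sD=\Omega(1)$.
- Andoni, Indyk and Krauthgamer [AIK] proved $sD=\Omega(d)$ on the cube.

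The last two are the EMD lower bounds recorded in [CJLW] and, in September 2026, in [PSW].

### New results

**Theorem 1.** *Let $\ell=\log\min\{n,N\}$.*

*(a) There is $r>0$ such that for every map $\Phi$ from $\mathrm{EMD}_n([m]^d)$ to a Hilbert space, there are $A,B$ with*
$$\|A-B\|\ge c\ell r\qquad\text{and}\qquad \|\Phi(A)-\Phi(B)\|\le C\max_{\|A'-B'\|\le r}\|\Phi(A')-\Phi(B')\|.$$

*(b) For every $D\ge1$ there is $r'>0$ such that every $s$-bit protocol for $\mathrm{Gap}(r',D)$ on $\mathrm{EMD}_n([m]^d)$, with any number of rounds, satisfies $sD\ge c\ell$.*

For $n\ge N$ and constant $s$, part (b) is optimal, by the $O(\log N)$ embedding into $L_1$. Part (a) gives the following strengthening of Theorem A.

**Corollary 2.** *The distortion of $\mathrm{EMD}([m]^d)$ into squared Hilbert space is $\Theta(\log N)$. Its distortion into $L_p$ is $\Theta_p(\log N)$ for every $0<p\le1$. For $0<\alpha\le1$, the $\alpha$-th power of the metric has distortion $\Theta((\log N)^\alpha)$, both into $L_1$ and into squared Hilbert space.*

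In high dimensions, a large approximation factor is necessary even for much longer messages.

**Theorem 3.** *Let $d_*=\min\{d,\log n\}$. For every $D\ge1$ there is $r>0$ such that every one-way $s$-bit protocol for $\mathrm{Gap}(r,D)$ on $\mathrm{EMD}_n([m]^d)$ satisfies*
$$sD\ge c\,2^{cd_*/D}.$$

In particular, consider two $n$-point multisets in $\{0,1\}^d$ with $d=\Theta(\log n)$. A one-pass $D$-approximation of their EMD needs $\Omega(n^{c/D}/D)$ bits, even for insertion-only streams. Polylogarithmic space therefore forces $D=\Omega(\log n/\log\log n)$. Approximation $O(\log n)$ is achievable in this setting [In].

### Methods and credit

Theorem 1 follows from Theorem A and a transfer theorem for arbitrary graphs (Section 2). The idea of using $\ell_1$-sums for such a transfer is due to Kalton [Ka], and was applied qualitatively in [NS, AKR]. The new point is that polynomially many summands, with polynomially bounded integer masses, suffice and lose only a constant factor. The step from a Poincaré inequality to a communication bound adapts [BJKS, AJP, AKR].

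Theorem 3 does not use Theorem A. It uses the quotient of the cube by a code, as in [KN, AIK], together with a new smoothing estimate (Lemma 9).

We use Kantorovich duality, extension of real Lipschitz functions, and the following standard facts.

- **(F1)** For $0<p\le1$, the distance $\|f-g\|_p^p$ on $L_p$ is a squared Hilbertian distance. So is $1-e^{-\|x-y\|^2}$ on a Hilbert space. The space $L_1$ embeds isometrically in $L_p$. For $0<\alpha\le1$, the $\alpha$-th power of an $L_1$ metric is an $L_1$ metric. See [BL, DL].
- **(F2)** For probability vectors, $\mathrm{TV}(P,P')^2\le\|\sqrt P-\sqrt{P'}\|_2^2\le \mathrm{KL}(P\|P')$, with natural logarithms.
- **(F3)** (Gilbert–Varshamov.) For large $d$, the space $\mathbb F_2^d$ has a subspace of dimension at least $3d/4$ whose nonzero vectors have weight at least $d/50$.
- **(F4)** (Small-set expansion [OD, §9.5].) Let $x$ be uniform in $\mathbb F_2^d$, and obtain $y$ by flipping each bit independently with probability $p\le1/2$. If $E$ has density $\delta$, then $\Pr(x,y\in E)\le\delta^{1/(1-p)}\le\delta^{1+p}$.

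## 2. The transfer theorem

**Theorem 4.** *There is a universal constant $B_0\ge1$ with the following property. Let $G$ be a connected graph with $q\ge2$ edges. Let $L$ be the infimal distortion of linear embeddings of $\mathrm{TC}(G)$ into finite-dimensional $\ell_1$ spaces. Suppose that a finite metric space $X$ contains at least $q^{B_0}$ isometric copies of $G$ at mutual distances at least $\operatorname{diam}G$, and that $n\ge q^{B_0}$. Then both conclusions of Theorem 1 hold for $\mathrm{EMD}_n(X)$, with $L$ in place of $\ell$.*

Orient the edges of $G$, and identify an edge $(u,v)$ with $\delta_u-\delta_v$. The unit ball of $\mathrm{TC}(G)$ is the symmetric convex hull of the edges. Let $\Lambda$ be the group of integer-valued elements of $\mathrm{TC}(G)$.

Fix a spanning tree. Its edges form a basis of $\Lambda$. Each coefficient of $y$ in this basis is $\pm y(V')$ for some vertex set $V'$. So the $\ell_1$ norm $|y|_1$ of the coefficient vector satisfies
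$$\|y\|\le|y|_1\le q\|y\|.\tag{1}$$
In particular $1\le L\le q$. Put $K=L/3$ and $S=q^2$.

### 2.1 A certificate with small integer masses

**Lemma 5.** *There are a random edge $e$, equal to each edge with probability at least $1/(2q)$, and a random $z\in\Lambda$ with $S/2\le\|z\|\le2S$, such that every linear functional $f$ satisfies*
$$\mathbb E|f(z)|\le\frac{2S}K\,\mathbb E|f(e)|.$$

*Proof.* Let $\mathcal Z$ be the finite set $\{z\in\Lambda:S/2\le\|z\|\le2S\}$. Consider seminorms $\mathcal N=\sum_i|f_i|$, where the $f_i$ are finitely many linear functionals.

We claim that no such seminorm is at most $K$ on all edges and at least $S$ on $\mathcal Z$. Suppose one is. Then $\mathcal N\le K\|\cdot\|$. Given $\|\nu\|=1$, round the tree coefficients of $S\nu$ to obtain $z\in\Lambda$ with $\|z-S\nu\|\le q/2$. Then $z\in\mathcal Z$, so
$$S\,\mathcal N(\nu)\ge S-Kq/2\ge S/2.$$
Thus $(f_i)$ has distortion at most $2K<L$, a contradiction.

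By the claim and homogeneity, the convex cone of vectors $\big((\mathcal N(e)/K)_e,(\mathcal N(z)/S)_{z\in\mathcal Z}\big)$ is disjoint from the open convex cone $\{(a,b):\max a<\min b\}$. Choose a nonzero functional $\beta\cdot b-\alpha\cdot a$ that is nonpositive on the first cone and nonnegative on the second.

Nonnegativity on the second cone forces $\alpha,\beta\ge0$ and $\sum\alpha_e=\sum\beta_z$. Normalize both sums to one. Taking $\mathcal N=|f|$ gives
$$\mathbb E_\beta|f(z)|\le (S/K)\,\mathbb E_\alpha|f(e)|.$$
Finally, average $\alpha$ with the uniform distribution on edges. ∎

### 2.2 From linear functionals to characters

For $\gamma\in\mathbb R/\mathbb Z$, let $|\gamma|$ be its distance to $0$. For powers of two $1\le a\le b$, define the nondecreasing function
$$\varphi_{a,b}(t)=\sum_{w=a,2a,4a,\dots,b}\min\{1/w,\ wt^2\}\qquad(t\ge0).$$
Summing geometric series gives
$$\varphi_{a,b}(t)\le\min\{2/a,\ 4t,\ 2bt^2\}.\tag{2}$$
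For $0<t\le1$, the term with the largest $w\le\min\{b,1/t\}$ gives
$$\varphi_{1,b}(t)\ge\tfrac12\min\{t,bt^2\}.\tag{3}$$
Let $R$ be the power of two in $[4q^6,8q^6)$.

**Lemma 6.** *Every homomorphism $\theta:\Lambda\to\mathbb R/\mathbb Z$ satisfies*
$$\mathbb E\,\varphi_{R,R^2}(|\theta(z)|)\le\frac{64S}K\,\mathbb E\,\varphi_{1,R^3}(|\theta(e)|).$$

*Proof.* Let $\tau$ be the maximum of $|\theta|$ over the edges. If $\tau\ge1/q$, the expectation on the right is at least $\tau^2/(2q)\ge1/(2q^3)$. The left side is at most $2/R$, so the inequality holds.

Now suppose $\tau<1/q$. Lift the value of $\theta$ on each edge to $[-\tau,\tau]$. Around a simple cycle, the signed sum of the lifts is an integer of absolute value less than one, so it is zero. The lifts therefore define a linear functional $f$ of norm $\tau$, with $f\equiv\theta\pmod 1$ on $\Lambda$.

Put $\bar f=\mathbb E|f(e)|\ge\tau/(2q)$. Then
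$$|\theta(z)|\le|f(z)|\le2S\tau\le4q^3\bar f.$$
By (2) and Lemma 5,
$$\mathbb E\,\varphi_{R,R^2}(|\theta(z)|)\le\min\Big\{\frac{8S}K\bar f,\ 32R^2q^6\bar f^2\Big\}\le\frac{8S}K\min\{\bar f,R^3\bar f^2\}.$$
The event $|f(e)|\ge\bar f/2$ contributes at least $\bar f/2$ to $\mathbb E|f(e)|$. So (3) gives
$$\mathbb E\,\varphi_{1,R^3}(|\theta(e)|)\ge\tfrac18\min\{\bar f,R^3\bar f^2\}.$$
The last two displays prove the lemma. ∎

### 2.3 A short step that dominates a long step

Put
$$k=4R^4,\qquad J=\lceil S/K\rceil,\qquad r=JR^3(3\log_2R+1).$$
Give $\Lambda^k$ the norm $\|y\|=\sum_j\|y_j\|$, and call its $k$ coordinates *blocks*.

**Proposition 7.** *There are random $\eta,\zeta\in\Lambda^k$, with $\eta$ symmetric and $\Pr(\eta=0)\ge1/2$, such that*
$$\|\eta\|\le r,\qquad Lr/36\le\|\zeta\|\le qr,$$
*and every homomorphism $\theta:\Lambda^k\to\mathbb R/\mathbb Z$ satisfies*
$$\mathbb E[1-\cos2\pi\theta(\zeta)]\le C_0\,\mathbb E[1-\cos2\pi\theta(\eta)].\tag{4}$$
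*Here $C_0\ge1$ is universal.*

*Proof.* Let $t_w$ be the difference of two independent uniform elements of $\{0,\dots,w\}$. We claim that
$$0\le\mathbb E\cos(2\pi t_w\gamma)=\Big(\frac{\sin\pi(w+1)\gamma}{(w+1)\sin\pi\gamma}\Big)^2\le1-\tfrac12\min\{1,w^2|\gamma|^2\}.\tag{5}$$
If $w|\gamma|\le1/2$, use $1-\cos2\pi x\ge8x^2$ for $|x|\le1/2$, together with $\mathbb Et_w^2\ge w^2/6$. Otherwise $w\ge2$, and $(w+1)\sin\pi|\gamma|\ge w\sin(\pi/(2w))\ge\sqrt2$. This proves (5).

Define two sums of independent terms. Each term is placed in an independently and uniformly chosen block.

- For each power of two $w\in[1,R^3]$, the sum $\eta_0$ contains $JR^3/w$ copies of $t_we$.
- For each power of two $w\in[R,R^2]$, the sum $\zeta_0$ contains $R^3/w$ copies of $\pm wz$, with uniform signs.

Write $\theta=(\theta_1,\dots,\theta_k)$, let $j$ be uniform in $[k]$, and set
$$a=JR^3\,\mathbb E\,\varphi_{1,R^3}(|\theta_j(e)|),\qquad b=R^3\,\mathbb E\,\varphi_{R,R^2}(|\theta_j(z)|).$$
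Lemma 6 gives $b\le64a$. Independence and (5) give
$$\mathbb E[1-\cos2\pi\theta(\eta_0)]\ge1-e^{-a/2}.$$
For $x_i\in[-1,1]$ we have $1-\prod x_i\le\sum(1-x_i)$. Also $1-\cos2\pi w\gamma\le20\min\{1,w^2|\gamma|^2\}$. Therefore
$$\mathbb E[1-\cos2\pi\theta(\zeta_0)]\le\min\{2,20b\}\le C(1-e^{-a/2}).$$

Let $\eta$ be $0$ or $\eta_0$ with equal probability. Then $\|\eta\|\le r$. The sum $\zeta_0$ has at most $2R^2$ terms, so with probability at least $1/2$ they occupy distinct blocks. Let $\zeta$ be $\zeta_0$ conditioned on this event. These two changes cost a factor of at most four, so (4) holds.

Finally, $\|\zeta\|$ lies between $\frac12SR^3(\log_2R+1)$ and $2SR^3(\log_2R+1)$. Since $S/K\le J\le2S/K$, it lies between $Kr/12=Lr/36$ and $2Kr\le qr$. ∎

### 2.4 Realization by multisets

Let $I$ be the set of tree edges in all $k$ blocks, so that $\Lambda^k=\mathbb Z^I$. Put
$$\varepsilon=\frac1{100C_0},\qquad Q=\lceil2q^2r/\varepsilon\rceil,\qquad\mathcal B=\{0,\dots,Q-1\}^I.$$
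For a suitable universal $B_0$, both $k$ and $Q|I|$ are at most $q^{B_0}$.

Identify the blocks with $k$ of the copies of $G$ in $X$. This embeds $\Lambda^k$ isometrically in $\mathrm{TC}(X)$. To see this, choose on each copy a norming 1-Lipschitz function with values in $[0,\operatorname{diam}G]$. Their union is 1-Lipschitz, and it extends to $X$.

Send $x\in\mathcal B$ to the multiset
$$\sum_{i=(u,v)\in I}\big(x_i\delta_u+(Q-x_i)\delta_v\big),$$
padded with $n-Q|I|$ copies of a fixed point. This embeds $\mathcal B$ isometrically in $\mathrm{EMD}_n(X)$. It suffices to prove both conclusions for $\mathcal B$.

We also regard $\mathcal B$ as the group $\mathbb Z_Q^I$, and let $U$ be uniform in it. Say that $U+y$ *wraps* if the sum in $\mathbb Z^I$ lies outside $\mathcal B$. By (1),
$$\Pr(U+y\text{ wraps})\le|y|_1/Q\le\varepsilon\qquad\text{if }\|y\|\le2qr.\tag{6}$$
For a Hilbert-valued map $F$ on $\mathbb Z_Q^I$, Parseval's identity gives
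$$\mathbb E\|F(U+y)-F(U)\|^2=2\sum_\theta\|\widehat F(\theta)\|^2(1-\cos2\pi\theta(y)).$$
Taking $U$ independent of $\eta$ and $\zeta$, we deduce from (4) that
$$\mathbb E\|F(U+\zeta)-F(U)\|^2\le C_0\,\mathbb E\|F(U+\eta)-F(U)\|^2.\tag{7}$$

### 2.5 Proof of conclusion (a)

By (6), $\mathcal B$ contains pairs at distance at least $Lr/36$. If $\Phi$ identifies such a pair, we are done. Otherwise, rescale so that the minimum of $\|\Phi(x)-\Phi(y)\|$ over these pairs is one. Let $\omega$ be the maximum of $\|\Phi(x)-\Phi(y)\|$ over pairs at distance at most $r$.

By (F1), choose $F$ with $\|F(x)-F(y)\|^2=1-e^{-\|\Phi(x)-\Phi(y)\|^2}$. Then (6) and (7) give
$$(1-\varepsilon)(1-e^{-1})\le C_0(\omega^2+\varepsilon).$$
Hence $\omega^2\ge1/(2C_0)$, as required. ∎

### 2.6 Proof of conclusion (b)

Let $t=\lfloor L/(200D)\rfloor$. If $t=0$, the conclusion follows from $s\ge1$. Otherwise take $r'=2tr$.

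We may assume that the protocol is a finite mixture of deterministic protocols. Repeat it a constant number of times to reduce the error to $1/100$, and append the answer to the transcript. The transcript then has entropy at most $s'=O(s)$.

Define a *smoothed protocol* on $\mathbb Z_Q^I$. Each player privately adds $t-1$ independent copies of $\eta$ to their input, and then they run the protocol. Let $\Pi$ consist of the public coins and the transcript. Let $P_{x,y}$ be its law on input $(x,y)$, and set
$$\psi(x,y)=\sqrt{P_{x,y}},\qquad F(x)=\psi(x,x).$$

*Short steps.* Run the smoothed protocol on $(U+\eta_1,U)$, and let $\eta_2,\dots,\eta_t$ be Alice's private noise. The $\eta_i$ are independent and play symmetric roles. Hence the conditional mutual information satisfies
$$t\,\mathrm I(\eta_1;\Pi\mid U)\le \mathrm I(\eta_1,\dots,\eta_t;\Pi\mid U)\le s'.$$
Put $\bar P_x=\mathbb E_\eta P_{x+\eta,x}$. By (F2),
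$$\mathbb E\big\|\psi(U+\eta,U)-\sqrt{\bar P_U}\big\|^2\le s'/t.$$
Since $\Pr(\eta=0)\ge1/2$, the same expression with $\eta=0$ is at most $2s'/t$. So
$$\mathbb E\|\psi(U+\eta,U)-\psi(U,U)\|^2\le6s'/t.$$
Apply the same argument to Bob. The pair $(U,U+\eta)$ is exchangeable, so the resulting bound can be written as
$$\mathbb E\|\psi(U+\eta,U)-\psi(U+\eta,U+\eta)\|^2\le6s'/t.$$
Thus $\mathbb E\|F(U+\eta)-F(U)\|^2\le24s'/t$, and (7) gives
$$\mathbb E\|F(U+\zeta)-F(U)\|^2\le24C_0s'/t.\tag{8}$$

*Long steps.* For fixed public coins, the inputs producing a given transcript form a rectangle. The players' noises are independent, so $\psi(x,y)_\pi=a_\pi(x)b_\pi(y)$ for some nonnegative functions $a_\pi,b_\pi$. Using $b_\pi(x)b_\pi(y)\le\frac12(b_\pi(x)^2+b_\pi(y)^2)$, we get
$$\langle F(x),F(y)\rangle\le\tfrac12\langle\psi(x,x),\psi(y,x)\rangle+\tfrac12.$$
All these vectors have norm one. By (F2),
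$$\|F(x)-F(y)\|^2\ge\tfrac12\,\mathrm{TV}(P_{x,x},P_{y,x})^2.\tag{9}$$

Suppose neither smoothed input wraps. On input $(U,U)$, the smoothed inputs are at distance at most $r'$. On input $(U+\zeta,U)$, they are at distance at least $Lr/36-2tr>Dr'$.

Each displacement from $U$ has norm at most $2qr$, so (6) applies. Correctness of the protocol gives
$$\mathbb E\,\mathrm{TV}(P_{U,U},P_{U+\zeta,U})\ge1-2/100-4\varepsilon\ge1/2.$$
By (9) and Jensen's inequality, the left side of (8) is at least $1/8$. Therefore $s\ge ct\ge cL/(400D)$. This completes the proof of Theorem 4. ∎

## 3. Application to grids

In this section a *grid* has side length and dimension at least two.

**Lemma 8.** *There is a universal $c_0\in(0,1)$ such that, for all sufficiently large $N$, the grid $[m]^d$ contains at least $N^{c_0}$ isometric copies of a grid $G_*$ with $|G_*|\ge N^{c_0}$, at mutual distances at least $\operatorname{diam}G_*$.*

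*Proof.* First suppose that $m$ exceeds a large constant. Let $m_0=\lfloor\sqrt m\rfloor$ and $G_*=[m_0]^d$. At least $(m/2)^d$ translates of $G_*$ fit inside $[m]^d$. An $\ell_1$ ball of radius $2dm_0$ in $\mathbb Z^d$ has at most
$$e^{2d}\sum_{x\in\mathbb Z^d}e^{-\|x\|_1/m_0}\le\big(e^2(2m_0+1)\big)^d$$
points. So we can greedily choose at least $m^{d/4}$ translation vectors at mutual distances greater than $2dm_0$. The corresponding copies are at distance at least $dm_0\ge\operatorname{diam}G_*$.

Otherwise $m$ is bounded and $d$ is large. Take $G_*=[2]^{\lfloor d/100\rfloor}$ in the first coordinates. Apply (F3) to the last $\lceil d/2\rceil$ coordinates. This gives at least $2^{3d/8}$ copies at mutual distances at least $d/100$. ∎

**Proof of Theorem 1.** If $\ell$ is bounded, both conclusions are trivial for small $c$. In (a), take $r=1$ and a pair at distance one. So assume $\ell$ is large, and put
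$$T=\min\{n,N\}^{c_0/(2B_0)}.$$
Then $4\le T\le|G_*|$.

We can pass from $[2]^2$ to $G_*$ by increasing the side length or the dimension by one at a time. Each step at most squares the number of vertices. So some subgrid $G$ of $G_*$ has $\sqrt T\le|G|\le T$.

Its number of edges $q$ is at most $T^2$, so $q^{B_0}\le\min\{n,N\}^{c_0}$. By Lemma 8, the hypotheses of Theorem 4 hold for $X=[m]^d$. By Theorem A, $L\ge c\log|G|\ge c'\ell$. ∎

**Proof of Corollary 2.** Take $n=N$. Suppose that
$$\|A-B\|^\alpha\le\|\Phi(A)-\Phi(B)\|^2\le D\|A-B\|^\alpha$$
for all $A,B$. Theorem 1(a) gives $(c\ell r)^\alpha\le C^2Dr^\alpha$, so $D\ge c'(\log N)^\alpha$.

By (F1), the same bound holds for embeddings of the $\alpha$-th power into $L_1$. An embedding into $L_p$ of distortion $D$ gives a map as above with exponent $\alpha=p$ and constant $D^p$. Hence $D\ge c_p\log N$.

All the upper bounds follow from (F1) and the $O(\log N)$ embedding into $L_1$. ∎

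## 4. The exponential lower bound

Both players will receive the same uniformly random background, plus independent Poisson noise, plus $M$ further objects each. The objects come in either correlated or independent pairs. We first show that changing one pair from correlated to independent has very little effect on a one-way protocol.

### 4.1 Changing one pair

Let $Z$ be a finite set with the uniform probability measure. Let $(u,v)$ be a random pair in $Z^2$ with uniform marginals. Suppose that, for some $\lambda\ge0$ and $0<p\le1/2$,
$$|\operatorname{Cov}(a(u),b(v))|\le\lambda\|a\|_2\|b\|_2\qquad\text{for all }a,b:Z\to\mathbb R,\tag{10}$$
$$\Pr(u,v\in E)\le\Pr(u\in E)^{1+p}\qquad\text{for all }E\subseteq Z.\tag{11}$$
Let $v'$ be uniform and independent of $u$. The pair $(u,v')$ also satisfies (11).

Let $\Gamma=\mathbb Z_Q^Z$, with standard generators $\mathbf e_z$. Let $U$ be uniform in $\Gamma$ and independent of everything else. For $k>0$, define
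$$W=\sum_{z\in Z}(N_{z,+}-N_{z,-})\mathbf e_z,$$
where the $N_{z,\pm}$ are independent Poisson variables of mean $\kappa=k/|Z|$. For a function $g$ on $\Gamma$, write
$$\bar g(x)=\mathbb Eg(x+W),\qquad\partial_zg(x)=g(x+\mathbf e_z)-g(x).$$

**Lemma 9.** *Let $g:\Gamma\to(0,\infty)$ satisfy $\max g\le e^\sigma\min g$, where $\sigma\ge1$. Let $h:\Gamma\to[0,1]$. If $\beta=3\sigma/k\le1$, then*
$$\big|\mathbb E\,\bar g(U+\mathbf e_u)\bar h(U+\mathbf e_v)-\mathbb E\,\bar g(U+\mathbf e_u)\bar h(U+\mathbf e_{v'})\big|\le\beta\big(\lambda+224\beta^{p/3}\big)\,\mathbb Eg(U).$$

*Proof.* **Step 1: gradient bounds.** Fix $x\in\Gamma$, and put
$$\rho_{z,\pm}=\frac{\bar g(x\pm\mathbf e_z)}{\bar g(x)},\qquad\phi_x^\pm(z)=|\rho_{z,\pm}-1|.$$
Tilt the Poisson variables by the density $g(x+W)/\bar g(x)$, which is at most $e^\sigma$. A Poisson variable $Y$ of mean $\kappa$ satisfies $\mathbb E[Yf(Y)]=\kappa\,\mathbb Ef(Y+1)$. So for each index $i=(z,\pm)$, the tilted mean of $N_i$ is $\kappa\rho_i$. Jensen's inequality under the tilted measure gives
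$$\sum_i\kappa\rho_i\ln\rho_i\le\ln\Big(e^\sigma\,\mathbb E\prod_i\rho_i^{N_i}\Big)=\sigma+\sum_i\kappa(\rho_i-1).$$
Since $\rho\ln\rho-\rho+1\ge\frac13\min\{|\rho-1|,|\rho-1|^2\}$, for either sign we obtain
$$\mathbb E_z\min\{\phi_x^\pm(z),\phi_x^\pm(z)^2\}\le\beta.\tag{12}$$

The variables $(N_{z,+}-\kappa)/\sqrt\kappa$ are orthonormal. Their inner products with $h(x+W)$ are $\sqrt\kappa\,\partial_z\bar h(x)$. Bessel's inequality gives
$$\mathbb E_z(\partial_z\bar h(x))^2\le1/k\le\beta.\tag{13}$$

**Step 2: splitting the gradient.** The pairs $(u,v)$ and $(u,v')$ have the same marginals. So the difference in the statement equals
$$\mathbb E\,\partial_u\bar g(U)\,\partial_v\bar h(U)-\mathbb E\,\partial_u\bar g(U)\,\partial_{v'}\bar h(U).\tag{14}$$
For $a,b>0$, let
$$\Theta(a,b)=(b-2a)_+-(a-2b)_+.$$
This function is antisymmetric and 2-Lipschitz in each variable. It satisfies
$$|b-a-\Theta(a,b)|\le\min\{|b-a|,a\},\qquad|\Theta(a,b)|\le|b-a|\,\mathbf 1_{\{|b-a|>a/2\}}.\tag{15}$$
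Put $\Theta_z(x)=\Theta(\bar g(x),\bar g(x+\mathbf e_z))$. By (12) and (15),
$$\mathbb E_z\big(\partial_z\bar g(x)-\Theta_z(x)\big)^2\le\beta\,\bar g(x)^2.$$
Apply (10) and (13) at each $x$. The contribution of $\partial_u\bar g-\Theta_u$ to (14) is then at most $\lambda\beta\,\mathbb Eg(U)$ in absolute value.

It remains to prove that every pair with uniform marginals satisfying (11) obeys
$$|\mathbb E\,\Theta_u(U)\,\partial_v\bar h(U)|\le112\,\beta^{1+p/3}\,\mathbb Eg(U).\tag{16}$$
Applying (16) to both $(u,v)$ and $(u,v')$ will finish the proof.

**Step 3: the four corners.** Translation invariance of $U$ gives
$$|\mathbb E\,\Theta_u(U)\,\partial_v\bar h(U)|=|\mathbb E\,\partial_v\Theta_u(U)\,\bar h(U+\mathbf e_v)|\le\mathbb E|\partial_v\Theta_u(U)|.$$
For $i,j\in\{0,1\}$, put $x_{ij}=U+i\mathbf e_u+j\mathbf e_v$ and
$$A_j=|\Theta(\bar g(x_{0j}),\bar g(x_{1j}))|,\qquad B_i=|\bar g(x_{i1})-\bar g(x_{i0})|.$$
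The triangle inequality and the Lipschitz bound on $\Theta$ give
$$|\partial_v\Theta_u(U)|\le\min\{A_0+A_1,\ 2B_0+2B_1\}\le2\sum_{i,j}\min\{A_j,B_i\}.$$

Fix $i,j$ and write $x=x_{ij}$. This point is uniform and independent of $(u,v)$. Let $\phi$ and $\phi'$ be the functions $\phi_x^\pm$ with signs $(-1)^i$ and $(-1)^j$, respectively. By antisymmetry and (15),
$$\min\{A_j,B_i\}\le\bar g(x)\min\big\{\phi(u)\mathbf 1_{\{\phi(u)>1/2\}},\ \phi'(v)\big\}.$$
So (16) follows if, for each fixed $x$, the last minimum has expectation at most $14\beta^{1+p/3}$.

**Step 4: small-set expansion.** Let $\tau=\beta^{p/3}/2$ and
$$w=\max\{\phi\mathbf 1_{\{\phi>\tau\}},\ \phi'\mathbf 1_{\{\phi'>\tau\}}\}.$$
The minimum in question is at most $\tau\mathbf 1_{\{\phi(u)>1/2\}}+\min\{w(u),w(v)\}$. By (12),
$$\Pr(\phi>1/2)\le4\beta,\qquad\mathbb Ew\le2\beta/\tau,\qquad\Pr(w>0)\le2\beta/\tau^2.$$
Applying (11) to the level sets of $w$ gives
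$$\mathbb E\min\{w(u),w(v)\}\le\int_0^\infty\Pr(w>t)^{1+p}\,dt\le\frac{2\beta}\tau\Big(\frac{2\beta}{\tau^2}\Big)^p.$$
Since $p\le1/2$ and $\beta\le1$, the total expectation is at most
$$2\beta^{1+p/3}+4\cdot8^p\,\beta^{1+2p(1-p)/3}\le14\beta^{1+p/3}.$$
This proves (16), and with it the lemma. ∎

### 4.2 Proof of Theorem 3

By restricting to a subcube, we may assume that the ground space is $\mathbb F_2^d$ and that $n\ge4^d$. We may also assume that $d$ is large, $D\le d$ and $s\le2^{d/8}$, because otherwise the conclusion is immediate for small $c$.

**The correlated pairs.** By (F3), choose a subspace $\mathcal C$ with $|\mathcal C|\le2^{d/4}$ such that every nonzero vector of $\mathcal C^\perp$ has weight at least $d/50$. Set
$$Z=\mathbb F_2^d/\mathcal C,\qquad p=10^{-5}/D,\qquad M=\lfloor2^{d/4}\rfloor,\qquad k=pM,\qquad Q=2^d.$$
Let $u,v$ be the cosets of the points $x,y$ in (F4). Then (11) holds.

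A function on $Z$ lifts to a function on the cube with Fourier support in $\mathcal C^\perp$. The noise multiplies a character of weight $j$ by $(1-2p)^j$. Therefore (10) holds with $\lambda=e^{-pd/25}$.

**The inputs.** Identify $\Gamma=\mathbb Z_Q^Z$ with $\{0,\dots,Q-1\}^Z$. Encode $x\in\Gamma$ by the multiset
$$n\delta_0+\sum_{z\in Z}x_z(\mathbf 1_z-|\mathcal C|\delta_0),$$
where $\mathbf 1_z$ is counting measure on the coset $z$. This measure has mass $n$. It is nonnegative because $n\ge Q2^d$.

Alice and Bob receive the encodings of
$$U+W+\sum_{i=1}^M\mathbf e_{u_i}\qquad\text{and}\qquad U+W'+\sum_{i=1}^M\mathbf e_{v_i},$$
respectively. Here $W'$ is an independent copy of $W$. In the *near* case, the pairs $(u_i,v_i)$ are independent copies of $(u,v)$. In the *far* case, they are independent copies of $(u,v')$.

**The distances.** The probability that either input wraps modulo $Q$ is at most $(4k+2M)/Q=o(1)$. Put $V=Md|\mathcal C|$. Without wrapping, the difference of the two multisets is
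$$\sum_{i=1}^M(\mathbf 1_{u_i}-\mathbf 1_{v_i})$$
plus a contribution from $W-W'$. The expected norm of that contribution is at most $4kd|\mathcal C|=4pV$.

In the near case, translate each coset $u_i$ onto $v_i$ by its noise vector. This has expected total cost $pV$. By Markov's inequality, the distance is at most
$$r:=500pV=\frac V{200D}$$
with probability at least $0.99-o(1)$.

In the far case, let $f$ be the distance to $\bigcup_iv_i$. This function is 1-Lipschitz and constant on cosets. A Hamming ball of radius $d/10$ has at most $2^{0.47d}$ points, so
$$\Pr\big(f(u_i)\le d/10\big)\le M|\mathcal C|\,2^{-0.53d}\le2^{-0.03d}.$$
With probability $1-o(1)$, at least half of the indices have $f(u_i)>d/10$. Testing against $f$ then shows that $\sum_i(\mathbf 1_{u_i}-\mathbf 1_{v_i})$ has norm at least $V/20$. Hence, with probability at least $0.99-o(1)$, the distance is at least $V/20-400pV>Dr$.

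So for a protocol solving $\mathrm{Gap}(r,D)$, the probability of answering "near" differs by at least $1/4$ between the two cases. Fix the coins so that this remains true.

**The hybrid argument.** For each of the $2^s$ messages $a$, let $g_a$ be $2^{-s}$ plus the indicator that Alice sends $a$. Let $h_a$ be the indicator that Bob answers "near" on receiving $a$. Then
$$\sum_a\mathbb Eg_a(U)=2,\qquad\max g_a\le e^{s+1}\min g_a.$$
The probability of answering "near" is
$$\sum_a\mathbb E\,\bar g_a\Big(U+\sum_i\mathbf e_{u_i}\Big)\,\bar h_a\Big(U+\sum_i\mathbf e_{v_i}\Big)-2^{-s}\sum_a\mathbb Eh_a(U).$$
The last term is the same in both cases.

Change the $M$ pairs from correlated to independent, one at a time. At each step, condition on the other pairs. This only translates $g_a$ and $h_a$, so Lemma 9 applies with
$$\sigma=s+1,\qquad\beta=\frac{3(s+1)}{pM}\le2^{-d/10}.$$
Summing over steps and messages gives
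$$\frac14\le2M\beta\big(\lambda+224\beta^{p/3}\big)\le\frac{6(s+1)}p\Big(e^{-pd/25}+224\cdot2^{-pd/30}\Big).$$
Since $p=10^{-5}/D$, this yields $sD\ge c\,2^{cd/D}$. ∎

## 5. What remains open

Corollary 2 is sharp for all $m,d\ge2$, and Theorem 1(b) is sharp for constant $s$ and $n\ge N$. We do not determine the full trade-off between $s$ and $D$. In particular, these results do not decide whether planar EMD has constant-factor sketches of polylogarithmic size. Theorem 3 is proved only for one-way protocols.
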